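\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\noi{\noindent}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{{\rm e}}
\newcommand{\qi}{{\rm qi}}
\newcommand{\fin}{\hfill$\square$\medskip}

\begin{document}

\title{\bf $s$-Rider sets are $q$-Sidon sets for every $q>s$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noi{\bf Abstract.} {\it We prove that, for $1<s<2$, every $s$-Rider set in a discrete abelian group is $q$-Sidon for all $q>s$. The threshold $s$ is best possible. Consequently, the Sidon exponent of an arbitrary set is determined by the size of its quasi-independent subsets, and the Sidon exponent of a union of two sets is the larger of their exponents. The main step is a lower bound for the uniform norm of any trigonometric polynomial in terms of its randomized norm and of the $\Lambda(p)$-constants of its spectrum.}
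\medskip

\noi{\bf AMS Classification numbers.} Primary: 43A46; secondary: 42A55; 42A61; 94A17
\medskip

\noi{\bf Key-words.} entropy; quasi-independent set; Rider set; Schur multiplier; Sidon exponent; stationary set

\section{Introduction}

Let $\Gamma$ be a discrete abelian group, written additively, and $G$ its compact dual, with Haar probability measure $dx$. For $\Lambda\subset\Gamma$, we write ${\cal P}_\Lambda$ for the space of trigonometric polynomials with spectrum in $\Lambda$. Given $1\le q\le2$, the set $\Lambda$ is \emph{$q$-Sidon} if there is a constant $C$ such that
\begin{equation}\label{sidon}
\|f\|_{F_q}:=\Big(\sum_\gamma|\hat f(\gamma)|^q\Big)^{1/q}\le C\,\|f\|_\infty,\qquad\forall f\in{\cal P}_\Lambda.
\end{equation}
The infimum $\sigma(\Lambda)$ of the admissible $q$ is the \emph{Sidon exponent} of $\Lambda$. The set is \emph{$s$-Rider} if, with independent random signs $\varepsilon_\gamma$,
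\begin{equation}\label{rider}
\|f\|_{F_s}\le C\,[\![f]\!],\qquad\forall f\in{\cal P}_\Lambda,
\qquad\text{where }\ [\![f]\!]=\E\,\Big\|\sum_\gamma\varepsilon_\gamma\hat f(\gamma)\gamma\Big\|_\infty .
\end{equation}
Averaging over the signs shows that $s$-Sidon sets are $s$-Rider.

Three theorems govern the case $q=s=1$. The union of two Sidon sets is Sidon (Drury \cite{Dru}). Every $1$-Rider set is Sidon (Rider \cite{Ri}). A set is Sidon exactly when its finite subsets other than $\{0\}$ contain quasi-independent subsets of proportional size (Pisier \cite{Pi2}). Here a set is \emph{quasi-independent} if it satisfies no non-trivial relation with coefficients $0,\pm1$.

For $1<s<2$, the randomized notion is well understood. The class of $s$-Rider sets is stable under finite unions, and Rodr\'{\i}guez-Piazza \cite{Ro} characterized it arithmetically. Lef\`evre, Li, Queff\'elec and Rodr\'{\i}guez-Piazza \cite{LLQR}, whose paper is our starting point, showed that $p$-stable variables in place of signs lead to the same scale of sets. They recall there the problem of going back from \eqref{rider} to \eqref{sidon}, that is, from most choices of signs to all of them.

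Sharp inequalities of type \eqref{sidon} have been obtained in the presence of a product structure. This covers products of Sidon sets (Edwards and Ross \cite{ER}, Johnson and Woodward \cite{JW}), their subsets, through Blei's combinatorial dimension (\cite{Bl1}, \cite{Bl2}), and products of $q$-Sidon sets which are also $\Lambda(2)$ (Bayart \cite{Ba}). For general sets, the best result we know of is due to Lef\`evre and Rodr\'{\i}guez-Piazza \cite{LR}: if $s<4/3$, an $s$-Rider set is $q$-Sidon for $q>s/(2-s)$. When $s\ge4/3$, this gives no $q<2$. We obtain the right threshold for every $s$.

\begin{theorem}\label{main}
Let $1<s<2$, let $\Lambda\subset\Gamma$ be an $s$-Rider set, and set $\kappa=520\,s/(2-s)$. For $f\in{\cal P}_\Lambda$, let $a_1^*\ge a_2^*\ge\cdots$ be the decreasing rearrangement of $|\hat f|$. Then
\begin{equation}\label{decay}
a_n^*\le C\,\frac{(2+\log n)^{\kappa}}{n^{1/s}}\,\|f\|_\infty,\qquad\forall n\ge1,
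\end{equation}
where $C$ depends only on $s$ and on the constant in \eqref{rider}. In particular, $\Lambda$ is $q$-Sidon for every $q>s$.
\end{theorem}

No exponent below $s$ is possible, since Blei \cite{Bl1} constructed $s$-Sidon sets which are $q$-Sidon for no $q<s$. We make no claim about the endpoint $q=s$ itself. Theorem~\ref{main} is enough to extend the three classical theorems to Sidon exponents: $\sigma(\Lambda)$ can be computed with random signs, it is given by an arithmetic formula, and $\sigma(\Lambda_1\cup\Lambda_2)=\max(\sigma(\Lambda_1),\sigma(\Lambda_2))$.
\medskip

Section~2 collects what we need about Rider sets. Section~3 contains the main step, a lower bound for $\|f\|_\infty$ which is valid for any spectrum and involves its $\Lambda(p)$-constants. In Section~4 we estimate these constants inside a Rider set. Section~5 combines the two estimates, and ends with consequences and comments.

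\section{Basic properties of Rider sets}

We first fix some notation. For a finite set $A\subset\Gamma$:
\begin{enumerate}
\item $|A|$ is its cardinality, and $\qi(A)$ is the largest cardinality of a quasi-independent subset of $A$;
\item $[\![A]\!]$ stands for $[\![\sum_{\gamma\in A}\gamma]\!]$;
\item for $p\ge2$, $\lambda_p(A)$ is the best constant in $\|f\|_p\le\lambda_p(A)\|f\|_2$, $f\in{\cal P}_A$.
\end{enumerate}
Quasi-independent sets have uniformly bounded Sidon constants. Hence Rudin's inequality (\cite{Ru}; see also \cite{LQR}) gives a numerical constant $C_1$ such that
\begin{equation}\label{rudin}
\lambda_p(B)\le C_1\sqrt p\qquad\text{for $B$ quasi-independent and $p\ge2$.}
\end{equation}
To $s\in(1,2)$ we attach the numbers $d\in(1,\infty)$ and $\alpha\in(1,2)$ defined by
\[
d=\frac{s}{2-s}\,,\qquad\frac1\alpha=1-\frac1{2d}\,\cdot
\]

\begin{theorem}[{\bf Rodr\'{\i}guez-Piazza} \cite{Ro}]\label{RP}
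There is a numerical constant $C_2$ such that, for every finite $A\subset\Gamma\setminus\{0\}$,
\begin{equation}\label{extract}
[\![A]\!]\le C_2\sqrt{|A|\,\qi(A)}.
\end{equation}
Moreover, for $\Lambda\subset\Gamma$, the following are equivalent:

$(1)$ $\Lambda$ is $s$-Rider;

$(2)$ there is $C$ such that $|A|\le C(1+\qi(A))^d$ for every finite $A\subset\Lambda$;

$(3)$ there is $K\ge1$ such that
\begin{equation}\label{moment}
\|f\|_r\le K\sqrt r\,\|f\|_{F_\alpha},\qquad\forall f\in{\cal P}_\Lambda,\quad\forall r\ge2.
\end{equation}
\end{theorem}

\noi See also \cite{LLQR}, Theorem~3.4 and Theorem~4.3 with $p=2$, where \eqref{moment} is written with the Orlicz norm $\psi_2$. The constant $K$ depends only on $s$ and on the constant in \eqref{rider}.
\medskip

The next lemma will let us discard most of the small coefficients of a polynomial.

\begin{lemma}\label{local}
Let $\Lambda$ satisfy \eqref{moment}, and let $E\subset\Lambda$ have $n\ge1$ elements. There is a trigonometric polynomial $P$ such that $\|P\|_1=1$, $\hat P\ge1/2$ on $E$, and the spectrum of $P$ contains at most $(3Kn)^{2d}$ points of $\Lambda$.
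\end{lemma}

\noi{\bf Proof.} Let $F\subset\Gamma$ be the set of sums of subsets of $E$, and let $P=|F|^{-1}\big|\sum_{\gamma\in F}\gamma\big|^2$. Then $\|P\|_1=1$ and $\hat P(\gamma)=|F\cap(F+\gamma)|/|F|$. For $\gamma\in E$ we have $F=F'\cup(F'+\gamma)$, where $F'$ is the set of sums of subsets of $E\setminus\{\gamma\}$. Hence $\hat P(\gamma)\ge|F'|/|F|\ge1/2$.

Let $A=\Lambda\cap(F-F)$, and let $D\in{\cal P}_A$ have all its coefficients on $A$ equal to $1$. The coefficients of $D^n$ add up to $|A|^n$. Its frequencies are combinations of elements of $E$ with integer coefficients in $[-n,n]$, so there are at most $(2n+1)^n$ of them. By the Cauchy--Schwarz inequality and \eqref{moment},
\[
|A|\le\sqrt{2n+1}\,\|D\|_{2n}\le3Kn\,|A|^{1/\alpha}.
\]
Thus $|A|\le(3Kn)^{2d}$.\fin

We write $H$ for Shannon entropy, with natural logarithms. We use its standard properties: the chain rule, strict concavity, the fact that conditioning does not increase entropy, and Gibbs' inequality
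\begin{equation}\label{gibbs}
H(X)+\E\log\varphi(X)\le\log\sum_x\varphi(x).
\end{equation}
Here $\varphi$ is positive on the finite set of values of $X$, over which the sum runs.

\section{A lower bound for the uniform norm}

This section is devoted to the following inequality. Nothing is assumed about the frequencies of $f$ outside $E$, apart from their number.

\begin{theorem}\label{key}
Let $E\subset\Gamma$ have $N\ge1$ elements, and let $k>0$ be such that
\begin{equation}\label{hyp}
\Big\|\sum_{\gamma\in E}\gamma\Big\|_r\le N\sqrt{r/k},\qquad\forall r\ge2.
\end{equation}
Let $f$ be a trigonometric polynomial with at most $M$ non-zero coefficients, such that $|\hat f|\ge\delta>0$ on $E$. Then, for every $p\ge2$,
\begin{equation}\label{keyineq}
\delta\sqrt{Nk}\le C\sqrt p\,M^{1/(2p)}\,\lambda_p(E)\,(2+\log N)^{5/2}\,\|f\|_\infty,
\end{equation}
where $C$ is a numerical constant.
\end{theorem}

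The model for the proof is Bernstein's inequality. Differentiating $f$ amounts to multiplying the matrix $(\hat f(\xi'-\xi))$ entrywise by $\varphi(\xi')-\varphi(\xi)$, where $\varphi$ is additive. A general group has no suitable additive function, and we build a substitute from the random walk with steps in $E$.

As in Avez's comparison of entropy and spectral radius \cite{Av}, we test the matrix on square roots of the laws of the walk. The expression of entropy increments through the first step, used in Lemma~\ref{time}, is classical (see \cite{KV}).
\medskip

Set $L=2+\log N$. Let $X_1,X_2,\ldots$ be independent and uniform on $E$. Let $S_t=X_1+\cdots+X_t$, with $S_0=0$, and let $\mu_t$ be the law of $S_t$. For $t\ge1$ and $\mu_t(\xi)>0$, put
\[
\pi_t(\xi,\gamma)={\mathbb P}(X_1=\gamma\mid S_t=\xi)=\frac{\mu_{t-1}(\xi-\gamma)}{N\mu_t(\xi)}\,,
\qquad
\Phi_t(\xi)=\big(\sqrt{\pi_t(\xi,\gamma)}\,\big)_{\gamma\in E}.
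\]
We give $\R^E$ its Euclidean norm $\|\cdot\|$. We first find a time at which the walk still gains entropy, while $\Phi_t(S_t)$ hardly moves.

\begin{lemma}\label{time}
If \eqref{hyp} holds with $k\ge30L$, there is $t\ge1$ such that
\[
H(S_{t+1})-H(S_t)\ge1\qquad\text{and}\qquad
\E\,\|\Phi_{t+1}(S_{t+1})-\Phi_t(S_t)\|^2\le\frac{60L^2}{k}\,\cdot
\]
\end{lemma}

\noi{\bf Proof.} Let $I_t=H(S_t)-H(S_{t-1})$. Since $H(S_t\mid X_1)=H(S_{t-1})$, we have $I_t=H(X_1)-H(X_1\mid S_t)$, so $0\le I_t\le L$. The law of $X_1$ given $(S_t,S_{t+1})$ is $\pi_t(S_t,\cdot)$. Therefore
\begin{equation}\label{hell}
I_t-I_{t+1}=\E\sum_{\gamma\in E}\pi_t(S_t,\gamma)\log\frac{\pi_t(S_t,\gamma)}{\pi_{t+1}(S_{t+1},\gamma)}
\ge\E\,\|\Phi_{t+1}(S_{t+1})-\Phi_t(S_t)\|^2,
\end{equation}
where we used $a\log(a/b)\ge2a-2\sqrt{ab}$. In particular, $I_t$ is non-increasing.

Let $T=\lfloor k/15\rfloor\ge k/30\ge L$. By Jensen's inequality, Parseval's identity and \eqref{hyp},
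\[
\e^{-H(S_T)}\le\sum_\xi\mu_T(\xi)^2=\Big\|\frac1N\sum_{\gamma\in E}\gamma\Big\|_{2T}^{2T}\le\Big(\frac{2T}{k}\Big)^T\le\e^{-2T}.
\]
Let $m=\lfloor T/L\rfloor$, so that $m\ge1$ and $m\ge k/(60L)$. Then
\[
2T\le I_1+\cdots+I_T\le mL+TI_{m+1}\le T+TI_{m+1},
\]
whence $I_{m+1}\ge1$. Choose $t\in\{1,\ldots,m\}$ with $I_t-I_{t+1}\le L/m$. Then $I_{t+1}\ge1$, and \eqref{hell} gives the second assertion.\fin

Fix such a $t$, and let $\Omega$ and $\Omega'$ be the supports of $\mu_t$ and $\mu_{t+1}$. For $x\in G$, let $f_x$ be the translate of $f$ with coefficients $\hat f(\gamma)\gamma(x)$. For a kernel $Q\colon\Omega\times\Omega'\to\C$, set
\[
{\cal B}_x(Q)=\sum_{\xi\in\Omega}\sum_{\xi'\in\Omega'}\widehat{f_x}(\xi'-\xi)\,Q(\xi,\xi')\,\sqrt{\mu_t(\xi)\,\mu_{t+1}(\xi')}.
\]
Let ${\cal C}$ be the closed convex hull of the kernels $a(\xi)a'(\xi')$ with $|a|=|a'|=1$. It is stable under pointwise products. Convolution by $\widehat{f_x}$ has norm $\|f\|_\infty$ on $\ell_2(\Gamma)$, and $\sqrt{\mu_t}$, $\sqrt{\mu_{t+1}}$ are unit vectors. Hence
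\begin{equation}\label{schur}
|{\cal B}_x(Q)|\le\|f\|_\infty,\qquad\forall Q\in{\cal C}.
\end{equation}
For arbitrary kernels $Q_x$ depending continuously on $x$, the inequality $\sum_\xi\sqrt{\mu_t(\xi)\mu_{t+1}(\xi+\gamma)}\le1$ gives the cruder bound
\begin{equation}\label{crude}
\int_G|{\cal B}_x(Q_x)|\,dx\le\|f\|_{F_1}\max_{\xi,\xi'}\int_G|Q_x(\xi,\xi')|\,dx.
\end{equation}

We need three standard Schur multipliers. The last one underlies M.~Riesz's proof of Bernstein's inequality.

\begin{lemma}\label{mult}
Let $D(\xi,\xi')=\varphi'(\xi')-\varphi(\xi)$, where $\varphi$ and $\varphi'$ are functions on $\Omega$ and $\Omega'$.

$(1)$ If $\varphi,\varphi'$ take values in $\R^E$, then $\exp(-\|D\|^2)\in{\cal C}$.

$(2)$ If they take values in $\R$, then $\exp(-|D|)\in{\cal C}$.

$(3)$ For every $R>0$ there is a continuous $\zeta\colon\C\to\C$ such that $\zeta(D)\in2R\,{\cal C}$ for all complex-valued $\varphi,\varphi'$, and
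\[
|z-\zeta(z)|\le2R\,(|z|/R)^p,\qquad\forall z\in\C,\quad\forall p\ge1.
\]
\end{lemma}

\noi{\bf Proof.} When $D$ is real, $\e^{i(\theta D+\theta_0)}\in{\cal C}$ for all real $\theta,\theta_0$. Assertions (1) and (2) follow, because $\e^{-\|y\|^2}$ and $\e^{-|y|}$ are the characteristic functions of a Gaussian law and of a Cauchy law. For (3), consider the triangular wave
\[
\zeta_0(y)=\frac{8R}{\pi^2}\sum_{l\ge0}\frac{(-1)^l}{(2l+1)^2}\,\sin\frac{(2l+1)\pi y}{2R}\,\cdot
\]
It equals $y$ on $[-R,R]$, it satisfies $|\zeta_0(y)|\le|y|$ everywhere, and the moduli of its Fourier coefficients add up to $R$. Take $\zeta(z)=\zeta_0({\rm Re}\,z)+i\,\zeta_0({\rm Im}\,z)$. Then $\zeta(D)\in2R\,{\cal C}$. Finally, $|z-\zeta(z)|$ vanishes for $|z|\le R$ and is always at most $2|z|$.\fin

\noi{\bf Proof of Theorem~\ref{key}.} We may assume $\delta=1$. If $k<30L$, the result follows from $\sqrt N\le\|f\|_2$. So let $k\ge30L$, and keep the notation above. Set
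\[
\eta=\frac1L\le\frac12\,,\qquad\beta^2=\frac{k}{120\,\e\,L^3}\,\cdot
\]
On $\Omega\times\Omega'$, define
\[
\Delta=\beta\big(\Phi_{t+1}(\xi')-\Phi_t(\xi)\big)\in\R^E,\qquad u=\frac{\mu_t(\xi)}{\mu_{t+1}(\xi')}\,,
\]
and the kernels
\[
w=\exp\Big(-\eta\,\Big|\log\frac uN\Big|-\|\Delta\|^2\Big),\qquad
W_x=\sum_{\gamma\in E}\frac{\overline{\gamma(x)}}{\hat f(\gamma)}\,\Delta_\gamma .
\]
By Lemma~\ref{mult}, $w\in{\cal C}$. For each $x$, the kernel $W_x$ has the form $\varphi'(\xi')-\varphi(\xi)$. We estimate
\[
J=\int_G{\cal B}_x(wW_x)\,dx
\]
from above and from below.
\medskip

\emph{Upper bound.} Let $R=\sqrt p\,M^{1/(2p)}\lambda_p(E)$, and let $\zeta$ be given by Lemma~\ref{mult}. By \eqref{schur},
\[
|{\cal B}_x(w\,\zeta(W_x))|\le2R\,\|f\|_\infty,\qquad\forall x\in G.
\]
For fixed $(\xi,\xi')$, the function $x\mapsto\overline{W_x}$ belongs to ${\cal P}_E$ and has $L^2$-norm at most $\|\Delta\|$. Since $y^p\e^{-y^2}\le p^{p/2}$ for $y\ge0$,
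\[
\int_Gw\,|W_x-\zeta(W_x)|\,dx\le2R\,\e^{-\|\Delta\|^2}\Big(\frac{\lambda_p(E)\|\Delta\|}{R}\Big)^p\le\frac{2R}{\sqrt M}\,\cdot
\]
We apply \eqref{crude} to this error term. As $\|f\|_{F_1}\le\sqrt M\,\|f\|_\infty$, we get
\begin{equation}\label{up}
|J|\le4R\,\|f\|_\infty.
\end{equation}

\emph{Lower bound.} By orthogonality of characters, integration in $x$ removes every pair with $\xi'-\xi\notin E$. For the other pairs, the coefficient of $f$ cancels. Thus
\[
J=\sum_{\gamma\in E}\sum_{\xi\in\Omega}w(\xi,\xi+\gamma)\,\Delta_\gamma(\xi,\xi+\gamma)\,\sqrt{\mu_t(\xi)\,\mu_{t+1}(\xi+\gamma)}.
\]
At the pair $(\xi,\xi+\gamma)$, put $v=\mu_{t-1}(\xi-\gamma)/\mu_t(\xi)$. There we have $u\le N$, and
\[
w=N^{-\eta}u^\eta\e^{-\|\Delta\|^2},\qquad
\Delta_\gamma=\beta\,\frac{\sqrt u-\sqrt v}{\sqrt N}\,,\qquad
\sqrt{\mu_t(\xi)\,\mu_{t+1}(\xi+\gamma)}=\frac{\mu_t(\xi)}{\sqrt u}\,\cdot
\]
Evaluate $u$, $v$ and $\Delta$ at the random pair $(S_t,S_{t+1})$, which equals $(\xi,\xi+\gamma)$ with probability $\mu_t(\xi)/N$. We obtain
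\begin{equation}\label{formula}
J=\beta N^{1/2-\eta}\Big(\E\big[u^\eta\e^{-\|\Delta\|^2}\big]-\E\big[u^{\eta-1/2}\sqrt v\,\e^{-\|\Delta\|^2}\big]\Big).
\end{equation}

By Lemma~\ref{time}, $\E\log u=H(S_{t+1})-H(S_t)\ge1$ and $\E\,\|\Delta\|^2\le\eta/(2\e)$. Also, $u^\eta\le N^\eta\le\e$. The first expectation in \eqref{formula} is therefore at least
\[
\E\,u^\eta-\e\,\E\,\|\Delta\|^2\ge1+\eta\,\E\log u-\frac\eta2\ge1+\frac\eta2\,\cdot
\]
For the second one, observe that
\[
\E\,v=\frac1N\sum_{\gamma\in E}\sum_{\xi\in\Omega}\mu_{t-1}(\xi-\gamma)\le1,\qquad
\E\,u^{-1}=\frac1N\sum_{\gamma\in E}\sum_{\xi\in\Omega}\mu_{t+1}(\xi+\gamma)\le1.
\]
By H\"older's inequality, it is at most $(\E\,u^{-1})^{1/2-\eta}(\E\,v)^{1/2}\le1$. Hence
\[
J\ge\frac{\beta\sqrt N}{2\e L}=\frac{\sqrt{Nk}}{2\e\sqrt{120\,\e}\;L^{5/2}}\,\cdot
\]
Together with \eqref{up}, this proves \eqref{keyineq}.\fin

\section{$\Lambda(p)$-constants inside a Rider set}

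To apply Theorem~\ref{key} we must control $\lambda_p(E)$. Inequality \eqref{moment} bounds it by $K\sqrt p$ times a power of $|E|$, which is too large. We show that this power can be replaced by a power of the logarithm. Throughout this section, $\Lambda$ satisfies \eqref{moment}.

\begin{theorem}\label{lambda}
There is $C=C(d,K)$ such that, for every non-empty finite $A\subset\Lambda$ and every $p\ge2$,
\[
\lambda_p(A)\le C\,p^{d/2}\,(1+\log|A|)^{512d}.
\]
\end{theorem}

Let $X=(X_1,\ldots,X_n)$ be a random vector with values in $A^n$; its coordinates are no longer assumed independent. We call $X$ \emph{balanced} if they all have the same law. We write $\Sigma X$ for their sum, and set
\[
R(X)=H(X\mid\Sigma X),\qquad T(X)=\sum_{i=1}^nH(X_i)-H(X)\ge0.
\]
Thus $R$ measures the number of representations of the sum, and $T$ the dependence between the coordinates. We begin by translating \eqref{moment}.

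\begin{lemma}\label{entropic}
If $X$ is balanced, of length $n\ge2$, and $\Sigma X$ is constant, then
\[
H(X)\le\frac n\alpha\,H(X_1)+n\log(K\sqrt n).
\]
\end{lemma}

\noi{\bf Proof.} Let $\nu$ be the law of $X_1$, and $g=\sum_\gamma\nu(\gamma)^{1/\alpha}\gamma$, so that $\|g\|_{F_\alpha}=1$. The sum of $\varphi(x)=\prod_i\nu(x_i)^{1/\alpha}$ over the $n$-tuples with a given sum is a Fourier coefficient of $g^n$. It is thus at most $\|g\|_n^n\le(K\sqrt n)^n$. Now apply \eqref{gibbs}.\fin

\begin{proposition}\label{RT}
Set $c=1024\,d$ and $\bar n=\max(n,64)$. There is $\Theta_0=\Theta_0(d,K)$ such that every balanced vector $X$ with values in $A^n$, $n\ge1$, satisfies
\[
\Psi(X):=\frac{R(X)-T(X)}n-d\log\bar n-c\log\Big(1+\frac{T(X)}n\Big)\le\Theta_0.
\]
\end{proposition}

We first check that this implies the theorem.
\medskip

\noi{\bf Proof of Theorem~\ref{lambda}.} Let $f\in{\cal P}_A$ with $\|f\|_2=1$, and let $n=\lceil p/2\rceil$. For $x\in A^n$ and $\xi\in\Gamma$, set
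\[
a(x)=\prod_{i=1}^n|\hat f(x_i)|,\qquad g(\xi)=\sum_{\Sigma x=\xi}a(x),\qquad Z=\sum_\xi g(\xi)^2\ge\|f\|_{2n}^{2n}.
\]
Let $X$ have law $a(x)g(\Sigma x)/Z$. It is balanced, and
\[
H(X)=\log Z-\E\log a(X)-\E\log g(\Sigma X),\qquad R(X)=\E\log g(\Sigma X)-\E\log a(X).
\]
By \eqref{gibbs}, $-2\,\E\log a(X)\ge\sum_iH(X_i)$. Adding the two identities gives $\log Z\le R(X)-T(X)$. Since $T(X)\le n\log|A|$, Proposition~\ref{RT} yields
\[
\|f\|_p^2\le Z^{1/n}\le\e^{\Theta_0}\,\bar n^d\,(1+\log|A|)^c .
\]
It remains to note that $\bar n\le32p$.\fin

To prove the proposition, we compare an extremal vector with a shorter one and a longer one. Two known devices are used: conditionally independent copies, as in entropic sumset theory \cite{Tao}, and conditioning on some coordinates to reduce the dependence between the others, as in \cite{RaTa}.
\medskip

\noi{\bf Proof of Proposition~\ref{RT}.} For each $n$, $\Psi$ is continuous on the compact set of balanced laws, and $\Psi\le\log|A|-d\log\bar n$. So $\Psi$ attains its maximum $\Theta$, taken over all lengths, at some $X$ of length $n$. We may assume $\Theta\ge0$. We may also assume $n\ge8$. Indeed, if $n<8$, concatenating eight independent copies of $X$ leaves $\bar n$ and $T/n$ unchanged and does not decrease $R/n$.

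Consider the laws on $A^n$ with the same one-dimensional marginals as $X$ and the same law of the sum. They form a convex set, invariant under permutations of the coordinates, on which $\Psi$ is a strictly increasing function of the entropy. Hence the law of $X$ is the unique element of maximal entropy in this set. In particular, $X$ is exchangeable. Moreover, with $S_i=X_1+\cdots+X_i$,
\begin{equation}\label{markov}
(X_1,\ldots,X_i)\ \text{ and }\ (X_{i+1},\ldots,X_n)\ \text{ are independent given }S_i .
\end{equation}
Otherwise, making them conditionally independent would give a law in the same set with larger entropy.

Write $h_i$, $R_i$, $T_i$ for the values of $H$, $R$, $T$ at $(X_1,\ldots,X_i)$, with $h_0=T_0=0$. Set
\[
t=\frac{T_n}n\,,\qquad j=\Big\lfloor\frac n8\Big\rfloor,\qquad U=(X_1,\ldots,X_j),\qquad V=(X_{j+1},\ldots,X_n).
\]

\emph{Step 1: a bound for $R_j$.} Let $b=d\log\bar n+2d\log K$. We claim that
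\begin{equation}\label{short1}
\frac{R_j}j\le b+8^{1-\alpha}\Big(\frac{R_n}n-b\Big)^+ .
\end{equation}
Let $2\le i\le n$. The chain rule and \eqref{markov} give $R_i-R_{i-1}=H(X_i\mid S_i)$. Conditionally on $S_i$, the vector $(X_1,\ldots,X_i)$ is balanced and has constant sum. By Lemma~\ref{entropic},
\[
R_i\le\frac i\alpha\,(R_i-R_{i-1})+ib\Big(1-\frac1\alpha\Big).
\]
With $\rho_i=R_i-ib$, this reads $\rho_{i-1}\le(1-\alpha/i)\rho_i$. Since $0<1-\alpha/i\le(1-1/i)^\alpha$, we get $\rho_j^+\le(j/n)^\alpha\rho_n^+$. This proves \eqref{short1}.
\medskip

\emph{Step 2: reducing the dependence in $U$.} We claim that there is a number $T^*$ such that $0\le T^*\le\min(T_j,\,jt/2)$ and
\begin{equation}\label{short2}
\frac{R_j-T^*}j\le\Theta+d\log\bar n+c\log\Big(1+\frac{T^*}j\Big).
\end{equation}
By exchangeability, the numbers
\[
\tau_i=T_i-T_{i-1}=H(X_1)-H(X_i\mid X_1,\ldots,X_{i-1})
\]
are non-negative and non-decreasing. Their sum is $nt$, and $4j\le n/2$, so $\tau_{4j}\le2t$.

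For $l\in\{0,j,2j,3j\}$, condition $U$ on $(X_{j+1},\ldots,X_{j+l})$. The conditional laws are balanced. By \eqref{markov}, the mean value of $R$ over these laws is $R_j$. The mean value of $T$ is
\[
T^{(l)}=j(h_{l+1}-h_l)-(h_{l+j}-h_l)=\sum_{i=l+1}^{l+j}(\tau_i-\tau_{l+1})\le j(\tau_{l+j}-\tau_{l+1}).
\]
These four numbers add up to at most $j\tau_{4j}\le2jt$, and $T^{(0)}=T_j$. Let $T^*$ be the smallest of them. Averaging the inequality $\Psi\le\Theta$ over the corresponding conditional laws gives \eqref{short2}, by concavity of the logarithm.
\medskip

\emph{Step 3: a longer vector.} We construct a balanced vector $Y$, with values in $A^{2n-j}$, such that
\begin{equation}\label{long}
T(Y)\le2T_n-T_j,\qquad R(Y)-T(Y)\ge2(R_n-T_n)-(R_j-T_j).
\end{equation}
Let $V'$ be a conditionally independent copy of $V$ given $S_j$, and set $S'=S_j+\Sigma V+\Sigma V'=S_n+\Sigma V'$. By \eqref{markov},
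\begin{equation}\label{two}
H(V\mid S_n)=R_n-R_j,\qquad H(V'\mid S_n,V)=H(V\mid S_j)=h_n-h_j .
\end{equation}
Let $V''$ be conditionally independent of $X$ given $S_n$, with $(S_n,V'')$ distributed as $(S_n,V')$. Then $Y=(X,V'')$ is balanced, and the chain rule gives
\[
H(Y)=h_n+H(V'\mid S_n),\qquad R(Y)=R_n+H(V'\mid S').
\]
By \eqref{two}, $H(Y)\ge2h_n-h_j$, which is the first inequality in \eqref{long}.

Next, $V$ and $V'$ play symmetric roles in $S'$, and $S'$ is a function of $(S_n,V')$. So $H(V'\mid S')=H(V\mid S')\ge H(V\mid S_n,V')$. Using \eqref{two} again,
\[
H(V'\mid S_n)+H(V'\mid S')\ge H(V,V'\mid S_n)=(R_n-R_j)+(h_n-h_j).
\]
Hence $R(Y)+H(Y)\ge2(R_n+h_n)-(R_j+h_j)$. Subtracting $(2n-j)H(X_1)$ gives the second inequality in \eqref{long}.
\medskip

\emph{Step 4: conclusion.} Set
\[
\omega=\frac j{2n}\in\Big[\frac1{32},\frac1{16}\Big],\qquad t_1=\frac{T^*}j\,,\qquad t_2=\frac{2T_n-T^*}{2n-j}\,\cdot
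\]
Then $\omega t_1+(1-\omega)t_2=t$, $t_1\le t/2$ and $t_2\le2t$. We combine \eqref{long} with $T^*\le T_j$ and $\Psi(Y)\le\Theta=\Psi(X)$, and divide by $2n$:
\begin{multline}\label{combine}
\Theta+d\log\bar n+c\log(1+t)\\
\le\omega\,\frac{R_j-T^*}j+(1-\omega)\big(\Theta+d\log(2\bar n)+c\log(1+t_2)\big).
\end{multline}

Suppose that $t\ge1$, and let $y_i=(1+t_i)/(1+t)$. Then $y_1\le3/4$ and $\omega y_1+(1-\omega)y_2=1$. We have $\log y_2\le y_2-1$. Since $y-1-\log y\ge1/32$ on $(0,3/4]$, we also have $\log y_1\le y_1-1-1/32$. Inserting \eqref{short2} in \eqref{combine} gives
\[
0\le d\log2+c\big(\omega\log y_1+(1-\omega)\log y_2\big)\le d\log2-\frac c{1024}<0,
\]
which is absurd.

Therefore $t<1$. Then $\Psi(X)=\Theta$ gives $R_n/n-b\le\Theta+c+1$. Inserting \eqref{short1} in \eqref{combine}, and using $T^*\ge0$, we find
\[
\Theta\le\omega\big(2d\log K+8^{1-\alpha}(\Theta+c+1)\big)+(1-\omega)(\Theta+d\log2+c\log3).
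\]
Consequently,
\[
(1-8^{1-\alpha})\,\Theta\le2d\log K+c+1+32\,(d\log2+c\log3).
\]
Since $\alpha>1$, this bounds $\Theta$ in terms of $d$ and $K$ only.\fin

\section{$s$-Rider sets are $q$-Sidon for $q>s$}

Following Pisier \cite{Pi1}, a set $\Lambda$ is \emph{stationary} if $[\![f]\!]\le C\|f\|_\infty$ on ${\cal P}_\Lambda$. Theorem~\ref{key} yields a bound for the stationarity constant of an arbitrary finite set.

\begin{theorem}\label{stat}
There is a numerical constant $C$ such that, for every non-empty finite $A\subset\Gamma$, every $f\in{\cal P}_A$ and every $p\ge2$,
\[
[\![f]\!]\le C\sqrt p\,|A|^{1/(2p)}\,\lambda_p(A)\,(2+\log|A|)^{9/2}\,\|f\|_\infty .
\]
\end{theorem}

\noi{\bf Proof.} In this proof, $C$ denotes numerical constants. Assume $\|f\|_\infty=1$, and set $L=2+\log|A|$ and $Q=\sqrt p\,|A|^{1/(2p)}\lambda_p(A)L^{5/2}\ge1$. Consider the level sets
\[
E_l=\{\gamma\ne0\,;\ 2^{-l}<|\hat f(\gamma)|\le2^{1-l}\},\qquad1\le l\le\lceil\log_2|A|\rceil .
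\]
The moduli of the remaining coefficients add up to at most $2$. By the contraction principle, $[\![f]\!]\le2+4\sum_l2^{-l}[\![E_l]\!]$. As there are at most $2L$ levels, it suffices to prove that
\begin{equation}\label{level}
2^{-l}[\![E_l]\!]\le CLQ .
\end{equation}

Partition $E_l$ into non-empty sets $B_1,\ldots,B_J$, where each $B_i$ is a quasi-independent subset of largest size of $E_l\setminus(B_1\cup\cdots\cup B_{i-1})$. The sizes $k_i=|B_i|$ are non-increasing. For $m\le J$, let $D_m$ be the union of the $B_i$ with $m\le i<2m$ and $i\le J$. Then $|D_m|\le mk_m$ and $\qi(D_m)\le k_m$, so \eqref{extract} gives
\[
[\![D_m]\!]\le C_2\,k_m\sqrt m .
\]
Now form a set $E$ by taking $k_m$ elements from each of $B_1,\ldots,B_m$. By \eqref{rudin} and the triangle inequality, $E$ satisfies \eqref{hyp} with $N=mk_m$ and $k=k_m/C_1^2$. Theorem~\ref{key}, applied to $f$ with $\delta=2^{-l}$, gives
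\[
2^{-l}k_m\sqrt m\le CQ .
\]
Hence $2^{-l}[\![D_m]\!]\le CQ$. The sets $D_1,D_2,D_4,\ldots$ partition $E_l$, and there are at most $2L$ of them. This proves \eqref{level}.\fin

Taking $p=2+\log|A|$ and using Theorem~\ref{lambda}, we see that Rider sets are stationary up to logarithms. The total power of the logarithm is $5+d/2+512d$, which is at most $520d=\kappa$.

\begin{corol}\label{almost}
Let $\Lambda$ be an $s$-Rider set, $1<s<2$. If $f\in{\cal P}_\Lambda$ has at most $M$ non-zero coefficients, then
\[
[\![f]\!]\le C(d,K)\,(2+\log M)^\kappa\,\|f\|_\infty .
\]
\end{corol}

\noi{\bf Proof of Theorem~\ref{main}.} We may assume $a_n^*>0$. Let $E\subset\Lambda$ be a set of $n$ frequencies on which $|\hat f|\ge a_n^*$, and let $P$ be given by Lemma~\ref{local}. The polynomial $g=f*P$ belongs to ${\cal P}_\Lambda$ and has at most $(3Kn)^{2d}$ non-zero coefficients. Moreover, $\|g\|_\infty\le\|f\|_\infty$ and $|\hat g|\ge a_n^*/2$ on $E$. By \eqref{rider} and Corollary~\ref{almost},
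\[
\tfrac12\,n^{1/s}a_n^*\le\|g\|_{F_s}\le C\,[\![g]\!]\le C'(2+\log n)^\kappa\,\|f\|_\infty .
\]
This is \eqref{decay}. For $q>s$, the series $\sum_nn^{-q/s}(2+\log n)^{q\kappa}$ converges, and \eqref{sidon} follows.\fin

We turn to the consequences announced in the Introduction. Let $\dim\Lambda\in[1,\infty]$ be the infimum of the $d\ge1$ for which there is a constant $C$ with $|A|\le C(1+\qi(A))^d$ for all finite $A\subset\Lambda$.

\begin{corol}[{\bf Arithmetic formula for the Sidon exponent}]\label{arith}
For every $\Lambda\subset\Gamma$,
\[
\sigma(\Lambda)=\frac{2\dim\Lambda}{1+\dim\Lambda}\,,
\]
the right-hand side being $2$ when $\dim\Lambda=\infty$. In particular, $\Lambda$ is $q$-Sidon for some $q<2$ if and only if $\dim\Lambda<\infty$.
\end{corol}

\noi{\bf Proof.} Let $1<s<2$. If $\Lambda$ is $s$-Sidon, it is $s$-Rider, and Theorem~\ref{RP} gives $\dim\Lambda\le s/(2-s)$. Conversely, if $\dim\Lambda<s/(2-s)$, then $\Lambda$ is $s$-Rider by Theorem~\ref{RP}, and Theorem~\ref{main} gives $\sigma(\Lambda)\le s$.\fin

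\begin{corol}[{\bf Unions and products}]\label{union}
For $\Lambda_1,\Lambda_2\subset\Gamma$,
\[
\sigma(\Lambda_1\cup\Lambda_2)=\max\big(\sigma(\Lambda_1),\sigma(\Lambda_2)\big).
\]
If $\Lambda_i\subset\Gamma_i$ is $s_i$-Sidon, with $1\le s_i<2$, for $1\le i\le m$, then $\Lambda_1\times\cdots\times\Lambda_m$ is $q$-Sidon for every $q>2D/(D+1)$, where $D=\sum_is_i/(2-s_i)$.
\end{corol}

\noi{\bf Proof.} A finite subset of $\Lambda_1\cup\Lambda_2$ has at least half of its points in one of the two sets. So $\dim(\Lambda_1\cup\Lambda_2)=\max(\dim\Lambda_1,\dim\Lambda_2)$.

If $A$ is a finite subset of the product, with projections $A_i$, then $|A|\le\prod_i|A_i|$. Also $\qi(A_i)\le\qi(A)$, because any lifting of a quasi-independent set is quasi-independent. So the product has dimension at most $D$. Both assertions now follow from Corollary~\ref{arith}.\fin

Bayart \cite{Ba} reaches $q=2D/(D+1)$ itself, under the additional assumption that the factors are $\Lambda(2)$-sets.
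\medskip

\noi{\bf Remark 1.} Let $1<q<p\le2$, with conjugate exponents $q'$ and $p'$. By Theorem~4.2 of \cite{LLQR}, the $p$-stable $q$-Rider sets introduced there are the $s$-Rider sets with $s=2q'/(2q'-p')$. They are therefore $r$-Sidon for every $r>2q'/(2q'-p')$, and this threshold is best possible.
\medskip

\noi{\bf Remark 2.} In Theorem~\ref{stat}, the factor $\lambda_p(A)$ cannot be replaced by a smaller power of it. On $(\Z/n\Z)\times\T^n$, with indices taken modulo $n$, consider
\[
f(x,z)=\sum_{j,l}\e^{2\pi il(x-j)/n}\,z_j=n\,z_x .
\]
Then $\|f\|_\infty=n$. Fixing $x$ and optimizing in $z$, Khintchine's inequality gives $[\![f]\!]\ge c\,n^{3/2}$. The spectrum $A$ has $n^2$ points and is a union of $n$ quasi-independent sets, so $\lambda_p(A)\le C_1\sqrt{np}$. For $p=2+\log n$, the two sides in Theorem~\ref{stat} agree up to logarithms.
\medskip

\noi{\bf Remark 3.} We have not tried to optimize $\kappa$, most of which comes from the constant $c$ in Proposition~\ref{RT}. Improving that proposition would not be enough to remove the logarithm from \eqref{decay}, since Theorem~\ref{key} has a logarithmic loss of its own.

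\end{document}
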